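\documentclass[a4paper,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite,tcolorbox}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}

\title{Linear and Square-Root Subpacketization Coded Caching\\ via Superposition Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study centralized coded caching with $K$ users when each file may be split into only polynomially many subfiles. At any constant cache fraction and subpacketization $F=K$, we achieve the rate $\exp(O((\log K)^{2/3}\log\log K))$ with uncoded placement. The best earlier rate, obtained from the Ruzsa--Szemer\'edi graphs of Alon, Moitra and Sudakov, is $\exp(O(\log K/\log\log K))$, and our construction improves those graphs as well. With $F\le K^{1+\epsilon}$, the rate falls to $(\log K)^{O(\log\log\log K)}$. A second scheme, with linear coded placement, attains this last rate with $F\le K^{1/2+\epsilon}$. The exponents $1$ and $1/2$ are optimal for symmetric uncoded and symmetric linear schemes, respectively. We do not settle whether polynomial subpacketization allows a constant rate.
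\end{abstract}

\section{Introduction}

In the coded caching problem of Maddah-Ali and Niesen \cite{MaN}, a server holding $N$ files broadcasts to $K$ users, each of which can store $M$ files. The caches are filled before the demands are known. For a constant cache fraction $M/N$, the scheme of \cite{MaN} meets all demands at a rate $R$ that is bounded independently of $K$. However, its \emph{subpacketization} $F$, the number of subfiles per file, is exponential in $K$.

Most attempts to reduce $F$ use placement delivery arrays (PDAs) \cite{PDA} or, equivalently, partitions of bipartite graphs into induced matchings \cite{strong}. Shangguan, Zhang and Ge \cite{SZG} obtained constant rate with subexponential $F$, showed that no PDA has constant rate with $F=O(K)$, and left the polynomial case open. Chittoor, Krishnan, Sushena Sree and Bhavana \cite{CKSB} used projective geometry to reach $F=K^{O(\log K)}$. Their main scheme (Scheme B) has rate $\Theta(K/(\log K)^t)$, where $t$ is a constant.

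Stronger asymptotic results come from Ruzsa--Szemer\'edi graphs. Fischer et al.\ \cite{FLN} and Goel, Kapralov and Khanna \cite{GKK} constructed $\nu$-vertex graphs made of $\nu^{\Omega(1/\log\log\nu)}$ induced matchings of linear size. Reading each matching as a user gives constant rate and $F=K^{O(\log\log K)}$. For polynomial $F$, the closest work to ours is that of Shanmugam, Tulino and Dimakis \cite{STD}. They used the nearly complete graphs of Alon, Moitra and Sudakov \cite{AMS}, which build on \cite{FL}, to obtain
\begin{equation}\label{eq:old}
F=K,\qquad R\le K^{\gamma},\qquad M/N\le K^{-\eta},\qquad \eta=e^{-O(1/\gamma)}.
\end{equation}
At a constant cache fraction, these graphs give $R=K^{O(1/\log\log K)}$. Recent work \cite{CWWC,YCWC,WPCWC} gives explicit linear subpacketization schemes for moderate $K$. To our knowledge, none improves on this asymptotic rate. Table~\ref{tab:main} places these results next to ours.

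\begin{table}[ht]
\centering
\caption{Asymptotic parameters at a constant cache fraction ($t$ and $\epsilon$ are constants).}
\label{tab:main}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Scheme}&\textbf{Placement}&\textbf{Subpacketization $F$}&\textbf{Rate $R$}\\\hline
Maddah-Ali and Niesen \cite{MaN}&uncoded&$e^{\Theta(K)}$&$O(1)$\\
Scheme B of \cite{CKSB}&uncoded&$K^{O(\log K)}$&$\Theta(K/(\log K)^t)$\\
From the graphs of \cite{FLN,GKK}&uncoded&$K^{O(\log\log K)}$&$O(1)$\\
Shanmugam et al.\ \cite{STD}, using \cite{AMS}&uncoded&$K$&$\exp(O(\log K/\log\log K))$\\\hline
Scheme I (Corollary \ref{cor:linear})&uncoded&$K$&$\exp(O((\log K)^{2/3}\log\log K))$\\
Scheme I (Corollary \ref{cor:poly})&uncoded&$K^{1+\epsilon}$&$(\log K)^{O(\log\log\log K)}$\\
Scheme II (Theorem \ref{thm:II})&linear&$K^{1/2+\epsilon}$&$(\log K)^{O(\log\log\log K)}$\\\hline
\end{tabular}
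\end{table}

\section{Summary of Main Contributions}

Section~\ref{sec:model} recalls the model. Section~\ref{sec:I} presents our main construction, Scheme I, which is a PDA. At $F=K$ it gives the rate in Table~\ref{tab:main}. It also replaces the exponentially small $\eta$ in \eqref{eq:old} by $\eta=\Omega(\gamma^3/\log^2(1/\gamma))$, and it yields nearly complete graphs with larger induced matchings than those of \cite{AMS}. Allowing $F\le K^{1+\epsilon}$ reduces the rate to $(\log K)^{O(\log\log\log K)}$.

Section~\ref{sec:II} presents Scheme II, which runs two copies of Scheme I on the same file, one of them in the Fourier basis. This nearly squares the number of users. Section~\ref{sec:lower} shows that neither exponent of $K$ in $F$ can be lowered in its class while the rate remains $K^{o(1)}$. Section~\ref{sec:concl} states what remains open. Both schemes are obtained by the probabilistic method and need large $K$. We make no claim about practical system sizes.

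Several ingredients are classical. Induced matchings made from translations and Euclidean geometry go back to \cite{Beh,RS} and appear in \cite{FLN,GKK,AMS}. Our translation vectors form a superposition code \cite{Cover}, and our caches come from random coverings by balls, as in \cite{Rogers}. The new step is to let the covering choose a user's codeword, one scale at a time, from a small subspace attached to that user.

\textbf{\textit{Notation:}} We write $[r]=\{1,\dots,r\}$, and $\log$ has base $2$. For a real vector, $|z|$ is the Euclidean norm and $\lfloor z\rceil$ is a coordinatewise rounding to nearest integers. Matrices are rounded in the same way, and $\|\cdot\|$ is the operator norm. Integer vectors are reduced modulo $p$ when combined with vectors over $\F_p$, but norms are always taken before reduction. Implied constants are absolute unless a subscript shows otherwise. In Table~\ref{tab:main} they may depend on the fixed parameters.

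\section{System Model}\label{sec:model}

\subsection{System Model}

Each of the files $W_1,\dots,W_N$ is a vector of $F$ subfiles over a finite field. User $k$ demands $W_{d_k}$ and must recover it exactly from its cache and a broadcast of $S$ symbols. The rate is $R=S/F$, taken over the worst-case demands. Our schemes work for every $N$.

A scheme is \emph{symmetric linear} if user $k$ stores $\Gamma_kW_i$ for every $i\in[N]$, where $\Gamma_k$ is a matrix with at most $MF/N$ rows, and if for each demand vector the broadcast is a linear function of the files. Linear schemes of this kind are studied in \cite{CLTW}. The placement is \emph{uncoded} if each $\Gamma_k$ selects a set of coordinates.

\subsection{Bipartite Graph based Coded Caching}

An uncoded placement is described by a bipartite graph $B$ between the users and the subfile indices, with $\{k,x\}$ an edge when $k$ does not cache subfile $x$. An \emph{induced matching} is a set of edges in which any two distinct edges $\{k,x\},\{j,x'\}$ satisfy $k\ne j$, $x\ne x'$ and $\{k,x'\},\{j,x\}\notin E(B)$.

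\begin{lemma}[\cite{strong}]\label{lem:bip}
Suppose that $B$ has $F$ subfile vertices, every user has degree at least $(1-\mu)F$, and $E(B)$ is partitioned into at most $S$ induced matchings. Then there is a scheme with uncoded placement, $M/N\le\mu$ and $R\le S/F$.
\end{lemma}
\begin{IEEEproof}
For each matching, send the sum of the subfiles $W_{d_k,x}$ over its edges $\{k,x\}$. Each user in the matching has cached every summand except its own.
\end{IEEEproof}

Deleting edges keeps the matchings induced. We may therefore make all user degrees equal to $\lceil(1-\mu)F\rceil$, which gives a PDA. We may also discard users.

\section{A New Low Subpacketization Scheme with Uncoded Placement (Scheme I)}\label{sec:I}

\subsection{Review of Some Euclidean Geometry}

A \emph{random frame} is an $m\times n$ matrix formed by the first $m$ rows of a Haar-distributed orthogonal matrix. We need the following standard estimates.

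\begin{lemma}\label{lem:geom}
Let $0<m<n$ be even integers and let $0<\delta<1$.
\begin{itemize}
\item[G1:] If $\theta$ is uniform on the unit sphere of $\mathbb R^n$, then $\Pr[\langle\theta,z\rangle>\delta|z|]\le e^{-\delta^2n/2}$ for every $z$.
\item[G2:] If $\Theta$ is a random frame, $|u|=1$ and $0<\gamma<1$, then $\Pr[|\Theta u|^2\ge\gamma]\le(en/m)^{m/2}(1-\gamma)^{(n-m)/2}$.
\item[G3:] The unit ball of $\mathbb R^m$ has a subset $\Lambda$ of size at most $(3/\delta)^m$ such that every point of the ball is within distance $\delta$ of $\Lambda$.
\item[G4:] If $\rho\ge2\sqrt m/\delta$, then $|\{b\in\Z^m:|b|\le(1-\delta)\rho\}|\le e^{-\delta m/2}\,|\{b\in\Z^m:|b|\le\rho\}|$.
\item[G5:] For $L\ge1$, at most $(15L)^n$ points of $\Z^n$ have norm at most $3L\sqrt n$.
\end{itemize}
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:geom}.
\end{IEEEproof}

\subsection{Shift Systems and an Illustrative Example}

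Both of our schemes are derived from the following structure.

\begin{definition}\label{def:shift}
A \emph{shift system} on $\F_p^n$, with user set $\cK$ and label set $\cL$, consists of sets $U_{k,\lambda}\subseteq\F_p^n$ and vectors $z_{k,\lambda}\in\F_p^n$ for $k\in\cK$, $\lambda\in\cL$. For each $k$, the sets $U_{k,\lambda}$ are disjoint, and their union is denoted by $U_k$. We require that
\begin{equation}\label{eq:sep}
x+z_{k,\lambda}-z_{j,\lambda}\notin U_k\qquad\text{whenever }j\ne k,\ x\in U_{k,\lambda}\text{ and }U_{j,\lambda}\ne\emptyset.
\end{equation}
\end{definition}

Given a set $X\subseteq\F_p^n$ of subfile indices, join user $k$ to each $x\in U_k\cap X$. If $x\in U_{k,\lambda}$, give this edge the \emph{color} $(\lambda,x+z_{k,\lambda})$.

\begin{lemma}\label{lem:color}
Every color class is an induced matching.
\end{lemma}
\begin{IEEEproof}
Let $\{k,x\}$ and $\{j,x'\}$ be distinct edges of the same color, with label $\lambda$. Then $x'=x+z_{k,\lambda}-z_{j,\lambda}$, so $j\ne k$. By \eqref{eq:sep}, $x'\notin U_k$. Hence $x'\ne x$, and $\{k,x'\}$ is not an edge. By symmetry, neither is $\{j,x\}$.
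\end{IEEEproof}

\begin{example}
Take $n=K$, $\cL=\F_p\setminus\{0\}$, $U_{k,\lambda}=\{x:x_k=\lambda\}$ and $z_{k,\lambda}=-\lambda e_k$. The point in \eqref{eq:sep} has $k$th coordinate zero, so it is not in $U_k$. With $X=\F_p^K$ we get $M/N=1/p$, $R\le p-1$ and $F=p^K$. This is essentially a scheme of \cite{PDA}.
\end{example}

In the example, a user reads one coordinate and its shift moves that coordinate to the center $0$. In Scheme I, a user reads a few linear forms at each of $r$ scales, and its shift moves their values close to a random center. A competing user's shift has a slightly shorter projection on these forms. It is then enough to cache slightly smaller balls around the centers, and those have little volume.

\subsection{Construction of Scheme I}\label{sec:constr}

\textbf{\underline{Parameters:}} Let $0<\delta\le1/100$ and $0<\mu\le1/2$, and let $r$ be a positive integer. Put $\beta=\mu/(8r)$. Let $m$ be the least even integer with $m\ge4\ln(1/\beta)/\delta$, and let $n$ be an even integer satisfying
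\begin{equation}\label{eq:n}
n\ge\frac m\delta\ln\frac1\delta .
\end{equation}
For $i\in[r]$, define
\[
Q=\lfloor2^{(1-29\delta)n}\rfloor,\qquad \kappa=\sqrt{\tfrac43+4\delta}<2,\qquad A=\frac n\delta,\qquad a_i=\frac{2^i\sqrt n}{\delta},\qquad \rho_i=Aa_i .
\]
Let $p$ be a prime with $2\rho_r<p\le4\rho_r$, which exists by Bertrand's postulate. Let $\cB_i$ and $\cB_i'$ be the sets of points of $\Z^m$ of norm at most $\rho_i$ and $(1-\delta)\rho_i$, respectively. Reduction modulo $p$ is injective on $\cB_i$. Take $\Lambda$ from G3 and put $\cL=\Lambda^r$. Fix orderings of $\Lambda$ and of each $\cB_i$.

\textbf{\underline{Users and shifts:}} The candidate users are the $Q^r$ leaves of a complete $Q$-ary tree. Leaves are at level $1$ and the root is at level $r+1$. The ancestor of a leaf $k$ at level $i$ is denoted by $k_i$, so that $k_1=k$. Give each nonroot vertex $v$ an independent random frame $\Theta_v$. If $v$ is at level $i$ and $u\in\Lambda$, set
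\[
V_v=\lfloor A\Theta_v\rceil\in\Z^{m\times n},\qquad w_v(u)=\lfloor a_i\Theta_v^{T}u\rceil\in\Z^n .
\]
The rounding errors satisfy
\begin{equation}\label{eq:round}
\|V_v-A\Theta_v\|\le\tfrac12\sqrt{mn}\le\tfrac12\delta A,\qquad |w_v(u)-a_i\Theta_v^Tu|\le\tfrac12\sqrt n\le\tfrac14\delta a_i .
\end{equation}
Since $\Theta_v\Theta_v^T=I$, it follows that
\begin{equation}\label{eq:own}
|V_vw_v(u)-\rho_iu|\le\tfrac12\delta A\left(1+\tfrac\delta4\right)a_i+\tfrac14\delta Aa_i\le\delta\rho_i .
\end{equation}
For a leaf $k$ and a label $\lambda=(\lambda_1,\dots,\lambda_r)$, put
\[
z^{(0)}_{k,\lambda}=0,\qquad z^{(i)}_{k,\lambda}=z^{(i-1)}_{k,\lambda}+w_{k_i}(\lambda_i),\qquad z_{k,\lambda}=z^{(r)}_{k,\lambda}.
\]
We call $\lambda$ \emph{admissible} for $k$ if, for every $i\in[r]$,
\begin{itemize}
\item[A1:] $|z^{(i)}_{k,\lambda}|\le\kappa a_i$, and
\item[A2:] $|\Theta_vz^{(i)}_{k,\lambda}|\le(1-4\delta)a_i$ for every sibling $v\ne k_i$ of $k_i$.
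\end{itemize}

\begin{lemma}\label{lem:adm}
For a fixed leaf $k$ and a fixed label $\lambda$, the probability that $\lambda$ is not admissible for $k$ is at most $2r\beta$.
\end{lemma}
\begin{IEEEproof}
See Appendix~\ref{app:adm}.
\end{IEEEproof}

\textbf{\underline{Caching phase:}} For each $i\in[r]$, form a set $C_i\subseteq\F_p^m$ of \emph{centers} by including every point with probability $\pi_i=\ln(1/\beta)/|\cB_i|$. We have $\pi_i\le1$ because $|\cB_i|\ge m$. These choices are independent of each other and of the frames.

For a leaf $k$ and $x\in\F_p^n$, we choose a label $\lambda=\lambda(k,x)$ in $r$ steps. At step $i$, the vector $z^{(i-1)}_{k,\lambda}$ is already determined. Let $b_i$ be the first element of $\cB_i$ such that
\begin{equation}\label{eq:center}
V_{k_i}\big(x+z^{(i-1)}_{k,\lambda}\big)+b_i\in C_i .
\end{equation}
If there is none, we say that step $i$ \emph{fails} and put $b_i=0$. Let $\lambda_i$ be the first point of $\Lambda$ within distance $\delta$ of $b_i/\rho_i$.

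Define $U_{k,\lambda}$ to be the set of all $x$ with $\lambda(k,x)=\lambda$ such that
\begin{itemize}
\item[E1:] no step fails,
\item[E2:] $\lambda(k,x)$ is admissible for $k$, and
\item[E3:] $V_{k_i}x+b\notin C_i$ for all $i\in[r]$ and all $b\in\cB_i'$.
\end{itemize}
Thus user $k$ caches subfile $x$ when one of these conditions is violated.

\begin{lemma}\label{lem:cache}
For every leaf $k$ and every $x\in\F_p^n$, we have $\Pr[x\notin U_k]\le\mu/2$.
\end{lemma}
\begin{IEEEproof}
Condition on all the frames and on $C_1,\dots,C_{i-1}$. The point $V_{k_i}(x+z^{(i-1)}_{k,\lambda})$ is then fixed, so each element of $\cB_i$ satisfies \eqref{eq:center} independently with probability $\pi_i$. This has two consequences. First, step $i$ fails with probability $(1-\pi_i)^{|\cB_i|}\le\beta$. Second, the conditional distribution of $b_i$ is the same for all values of the conditioning variables. Hence $(b_1,\dots,b_r)$, and with it $\lambda(k,x)$, is independent of the frames.

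Admissibility of a fixed label depends only on the frames. By Lemma~\ref{lem:adm}, E2 is therefore violated with probability at most $2r\beta$. By G4, E3 is violated at level $i$ with probability at most
\[
\pi_i|\cB_i'|\le\ln(1/\beta)e^{-\delta m/2}\le\beta^2\ln(1/\beta)\le\beta .
\]
The total is at most $4r\beta=\mu/2$.
\end{IEEEproof}

\textbf{\underline{Delivery phase:}} The server sends one sum for each color. The next lemma shows that this is valid.

\begin{lemma}\label{lem:sep}
For every outcome of the random choices, the sets $U_{k,\lambda}$ and vectors $z_{k,\lambda}$ form a shift system.
\end{lemma}
\begin{IEEEproof}
For fixed $k$, the sets $U_{k,\lambda}$ are disjoint by definition. Let $j\ne k$, $x\in U_{k,\lambda}$ and $U_{j,\lambda}\ne\emptyset$. By E2, $\lambda$ is admissible for $j$. Let $i$ be the highest level with $j_i\ne k_i$, and put $v=k_i$. Then $v$ is a sibling of $j_i$. The contributions of the levels above $i$ cancel, so
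\[
x':=x+z_{k,\lambda}-z_{j,\lambda}=x+z^{(i-1)}_{k,\lambda}+w_v(\lambda_i)-z^{(i)}_{j,\lambda}.
\]
Take $b_i$ from step $i$ for the pair $(k,x)$, and define the integer vector
\[
b=V_vz^{(i)}_{j,\lambda}+\big(b_i-V_vw_v(\lambda_i)\big).
\]
Then $V_vx'+b=V_v(x+z^{(i-1)}_{k,\lambda})+b_i$, which belongs to $C_i$ by E1 and \eqref{eq:center}. Conditions A1 and A2 for $j$, together with \eqref{eq:round}, give
\[
|V_vz^{(i)}_{j,\lambda}|\le(1-4\delta)\rho_i+\tfrac12\delta\kappa\rho_i\le(1-3\delta)\rho_i .
\]
The choice of $\lambda_i$ and \eqref{eq:own} give $|b_i-V_vw_v(\lambda_i)|\le2\delta\rho_i$. Hence $b\in\cB_i'$. So $x'$ violates E3 for user $k$, and $x'\notin U_k$.
\end{IEEEproof}

\begin{tcolorbox}
\begin{theorem}\label{thm:I}
\textbf{(Scheme I)} Let $\delta,\mu,r,m,n,p$ be as above, and let $Z=\{z\in\Z^n:|z|\le2^{r+1}\sqrt n/\delta\}$. For every nonempty $X\subseteq\F_p^n$, there is a shift system with $|U_k\cap X|\ge(1-\mu)|X|$ for all of its users. It defines a PDA scheme with
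\[
K\ge2^{(1-30\delta)rn},\qquad F=|X|,\qquad\frac MN\le\mu,\qquad R\le\left(\frac3\delta\right)^{rm}\frac{|X+Z|}{|X|}.
\]
Moreover, $|\cL|\le(3/\delta)^{rm}$, and for each user $k$ there are $rm$ linear forms on $\F_p^n$ whose values at $x$ determine membership of $x$ in every $U_{k,\lambda}$.
\end{theorem}
\end{tcolorbox}
\begin{IEEEproof}
By Lemma~\ref{lem:cache}, there is an outcome in which the average of $|X\setminus U_k|/|X|$ over the leaves is at most $\mu/2$. Keep the leaves for which this ratio is at most $\mu$. Since $\delta n\ge2$, their number is at least
\[
Q^r/2\ge2^{(1-29\delta)rn-r-1}\ge2^{(1-30\delta)rn}.
\]
By E2 and A1, every color lies in $\cL\times(X+Z)$. Lemmas~\ref{lem:bip}, \ref{lem:color} and \ref{lem:sep} now give the scheme. Finally, $\lambda(k,x)$ and E1--E3 depend on $x$ only through $V_{k_1}x,\dots,V_{k_r}x$.
\end{IEEEproof}

\subsection{Asymptotic Analysis and Comparison with the State of the Art}

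Taking $X$ inside a box gives linear subpacketization.

\begin{tcolorbox}
\begin{corollary}\label{cor:linear}
For all sufficiently large $K$ and all $\eta$ with $\frac{\log\log K}{\log K}\le\eta\le\frac12$, there is a PDA scheme for $K$ users with
\[
F=K,\qquad\frac MN\le K^{-\eta},\qquad R\le K^{O(\eta^{1/3}\log^{2/3}(1/\eta))}.
\]
In particular, $F=K$ and $M/N\le1/\log K$ are achievable with $R\le\exp\big(O((\log K)^{2/3}\log\log K)\big)$.
\end{corollary}
\end{tcolorbox}

Taking $X=\F_p^n$ gives a tradeoff controlled by the depth of the tree.

\begin{tcolorbox}
\begin{corollary}\label{cor:poly}
Fix $0<\epsilon<1$ and $0<\mu\le1/2$. For all sufficiently large $K$ and every integer $1\le r\le\sqrt{\log K}$, there is a PDA scheme for $K$ users with
\[
\frac MN\le\mu,\qquad F\le K^{1+\epsilon/2+4(\log\log K)/r},\qquad R\le(r/\mu)^{O(r\epsilon^{-1}\log(2/\epsilon))}.
\]
In particular, $r=\lceil8\epsilon^{-1}\log\log K\rceil$ gives $F\le K^{1+\epsilon}$ and $R\le(\log K)^{O_{\epsilon,\mu}(\log\log\log K)}$.
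\end{corollary}
\end{tcolorbox}

Both corollaries are proved in Appendix~\ref{app:asym}. Each has smaller subpacketization and smaller rate than Scheme B of \cite{CKSB}, and each improves on the rate of \cite{STD}, the second at the price of a factor $K^\epsilon$ in $F$. The case $r=1$ of Corollary~\ref{cor:poly} has constant rate and $F=K^{O(\log\log K)}$. This is the order already implied by \cite{FLN,GKK}, and we do not claim it as new.

\begin{remark}
Corollary~\ref{cor:linear} also improves the geometric construction of \cite{AMS}. Split $\nu$ vertices into $\lceil\log\nu\rceil$ nearly equal parts. Between every two parts, place our bipartite graph, deleting a vertex where necessary. The parts contain no edges, so the matchings remain induced. The result has $(1-O(1/\log\nu))\binom\nu2$ edges, partitioned into induced matchings of average size at least
\[
\nu\exp\big(-O((\log\nu)^{2/3}\log\log\nu)\big).
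\]
The corresponding size in \cite{AMS} is $\nu^{1-O(1/\log\log\nu)}$.
\end{remark}

\section{A Square-Root Subpacketization Scheme with Coded Placement (Scheme II)}\label{sec:II}

Take a shift system from Theorem~\ref{thm:I} with $X=\F_p^n$, cache fraction at most $\mu_0$, and $K_0$ users. Put $s=rm$ and assume that $2s\le n$. Let $H_k\subseteq\F_p^n$ be the span of the coefficient vectors of the $s$ linear forms of user $k$. The field $\F_q$ with $q=2^{p-1}$ contains a primitive $p$th root of unity $\omega$. We regard a file as a function $f:\F_p^n\to\F_q$, and we use the translation and modulation operators
\[
(\tau_zf)(x)=f(x-z),\qquad(\chi_\xi f)(x)=\omega^{\langle\xi,x\rangle}f(x),\qquad\text{which satisfy}\quad\chi_\xi\tau_z=\omega^{\langle\xi,z\rangle}\tau_z\chi_\xi .
\]

Let $P_{k,\lambda}$ denote multiplication by the indicator function of $U_{k,\lambda}$. Put $P_k=\sum_\lambda P_{k,\lambda}$ and $T_{k,\lambda}=\tau_{z_{k,\lambda}}$. Property \eqref{eq:sep} says that
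\begin{equation}\label{eq:op}
P_{k,\lambda}T_{k,\lambda}^{-1}T_{j,\lambda}P_k=0\qquad\text{if }j\ne k\text{ and }U_{j,\lambda}\ne\emptyset .
\end{equation}
The set $U_{k,\lambda}$ is a union of cosets of $H_k^\perp$. Fourier inversion is valid because $p$ is odd, and it shows that $P_{k,\lambda}$ is a linear combination of the $\chi_\xi$ with $\xi\in H_k$.

For $J\in GL_n(\F_p)$, define the invertible transform
\[
(\Psi f)(y)=\sum_x\omega^{\langle x,J^{-1}y\rangle}f(x),
\]
and write $\widehat G=\Psi G\Psi^{-1}$ for any operator $G$. Direct substitution gives $\widehat{\tau_z}=\chi_{J^{-T}z}$ and $\widehat{\chi_\xi}=\tau_{-J\xi}$. Hence each $\widehat T_{l,\lambda}$ is a modulation, and each $\widehat P_{l,\lambda}$ is a linear combination of translations by elements of $JH_l$.

Call an ordered pair $(k,l)$ of users \emph{compatible} if $JH_l\subseteq H_k^\perp$. For such a pair, $P_{k,\lambda}$ commutes with $\widehat P_{l,\lambda'}$ for all $\lambda,\lambda'$.

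\begin{lemma}\label{lem:pairs}
For some $J$, at least $K_0^2\,p^{-s(s+1)}$ pairs are compatible.
\end{lemma}
\begin{IEEEproof}
Choose $J$ uniformly, and expose the images of a basis of $H_l$ one at a time. There are at most $s$ of them. Given that the earlier images lie in $H_k^\perp$, the next one does so with probability at least $(p^{n-s}-p^{s-1})/p^n\ge p^{-s-1}$. Each pair is thus compatible with probability at least $p^{-s(s+1)}$, and the claim follows by averaging.
\end{IEEEproof}

The users of Scheme II are the compatible pairs for such a $J$.

\textbf{\underline{Caching phase:}} User $(k,l)$ stores $(I-P_k\widehat P_l)W_i$ for every $i$, written in a basis of the image of this operator. Since $I-P_k\widehat P_l=(I-P_k)+P_k(I-\widehat P_l)$, its rank is at most $2\mu_0p^n$.

\textbf{\underline{Delivery phase:}} Call $(j,h)$ \emph{active} for $(\lambda,\lambda')\in\cL^2$ if $U_{j,\lambda}$ and $U_{h,\lambda'}$ are both nonempty. For each $(\lambda,\lambda')$, the server sends
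\[
Y_{\lambda,\lambda'}=\sum_{(j,h)\text{ active}}T_{j,\lambda}\widehat T_{h,\lambda'}W_{d_{(j,h)}} .
\]
The rate is $|\cL|^2$.

\begin{lemma}\label{lem:decode}
Every user recovers its demanded file.
\end{lemma}
\begin{IEEEproof}
Let $(k,l)$ be active for $(\lambda,\lambda')$. Using its cache, this user replaces every file $W$ in $Y_{\lambda,\lambda'}$ by $P_k\widehat P_lW$. It then applies $P_{k,\lambda}\widehat P_{l,\lambda'}\widehat T_{l,\lambda'}^{-1}T_{k,\lambda}^{-1}$. The operator that now acts on $W_{d_{(j,h)}}$ is
\[
P_{k,\lambda}\widehat P_{l,\lambda'}\widehat T_{l,\lambda'}^{-1}T_{k,\lambda}^{-1}T_{j,\lambda}\widehat T_{h,\lambda'}P_k\widehat P_l
=c\,\big(P_{k,\lambda}T_{k,\lambda}^{-1}T_{j,\lambda}P_k\big)\big(\widehat P_{l,\lambda'}\widehat T_{l,\lambda'}^{-1}\widehat T_{h,\lambda'}\widehat P_l\big),
\]
where $c$ is a power of $\omega$ and $c=1$ if $j=k$. Here we used three facts: translations and modulations commute up to a scalar, $P_k$ commutes with modulations, and $\widehat P_{l,\lambda'}$ commutes with translations and with $P_k$.

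By \eqref{eq:op}, the first factor vanishes if $j\ne k$. By \eqref{eq:op} conjugated by $\Psi$, the second vanishes if $h\ne l$. The user therefore obtains $P_{k,\lambda}\widehat P_{l,\lambda'}W_{d_{(k,l)}}$. If $(k,l)$ is not active, this vector is zero. Summing over all $(\lambda,\lambda')$ gives $P_k\widehat P_lW_{d_{(k,l)}}$, and the rest of the file is cached.
\end{IEEEproof}

\begin{tcolorbox}
\begin{theorem}\label{thm:II}
\textbf{(Scheme II)} Fix $0<\epsilon<1$ and $0<\mu\le1/2$. For all sufficiently large $K$, there is a symmetric linear scheme over $\F_2$ for $K$ users with
\[
\frac MN\le\mu,\qquad F\le K^{1/2+\epsilon},\qquad R\le(\log K)^{O_{\epsilon,\mu}(\log\log\log K)}.
\]
\end{theorem}
\end{tcolorbox}
\begin{IEEEproof}
Use the shift system behind the last assertion of Corollary~\ref{cor:poly}, with $\epsilon/2$ in place of $\epsilon$, with $\mu_0=\mu/2$, and with $K_0=\lceil K^{1/2+\epsilon/4}\rceil$. By Appendix~\ref{app:asym}, its parameters satisfy
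\[
p=(\log K)^{O_\epsilon(1)},\qquad s=O_{\epsilon,\mu}(\log\log K\log\log\log K),\qquad n=\Theta_\epsilon(\log K/\log\log K).
\]
Hence $2s\le n$ and $p^{s(s+1)}=K^{o(1)}$. Lemma~\ref{lem:pairs} then supplies at least $K$ users. All operations are $\F_2$-linear, and the number of bits in a file is
\[
F=(p-1)p^n\le pK_0^{1+\epsilon/2}\le K^{1/2+\epsilon}.
\]
The rate $|\cL|^2$ is at most the square of the bound in Corollary~\ref{cor:poly}.
\end{IEEEproof}

\section{Lower Bounds for Symmetric Caching}\label{sec:lower}

For symmetric uncoded placement and $N\ge K$, every delivery scheme satisfies $RF\ge(K+F)(1-M/N)-1$ \cite[Corollary 3]{CKSB}. Scheme II lies far below this bound, so it could not have been obtained with such a placement. The next theorem is the corresponding bound for linear schemes. Similar linear independence arguments are used for storage codes in \cite{TWB}.

\begin{tcolorbox}
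\begin{theorem}\label{thm:lower}
Every symmetric linear scheme with $N\ge K$ and $M<N$, over any field, satisfies $RF^2\ge K$.
\end{theorem}
\end{tcolorbox}
\begin{IEEEproof}
Let user $j$ demand $W_j$ for $j\in[K]$, and set all other files to zero. The broadcast is $\sum_jE_jW_j$ for some $S\times F$ matrices $E_j$. Suppose that $\sum_jc_jE_j=0$ with $c_k\ne0$. Since $M<N$, there is a nonzero vector $u\in\ker\Gamma_k$. For the library $W_j=c_ju$, both the broadcast and the cache of user $k$ are zero, just as for the zero library. But $W_k\ne0$, so user $k$ cannot decode correctly in both cases. Thus $E_1,\dots,E_K$ are linearly independent, and $K\le SF=RF^2$.
\end{IEEEproof}

Combining these bounds with Corollary~\ref{cor:linear} and Theorem~\ref{thm:II} gives the following.

\begin{corollary}
Fix a cache fraction in $(0,1)$ and let $N\ge K$. The infimum of the exponents $\alpha$ for which $F\le K^{\alpha}$ and $R=K^{o(1)}$ are simultaneously achievable is $1$ for symmetric uncoded placement and $1/2$ for symmetric linear schemes.
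\end{corollary}

\section{Conclusion and Discussion}\label{sec:concl}

We have lowered the rate achievable with linear and polynomial subpacketization, and determined the least subpacketization exponent that allows rate $K^{o(1)}$ in two classes of schemes. The following questions remain open.
\begin{itemize}
\item Does polynomial subpacketization allow a constant rate at a constant cache fraction? Our rate $(\log K)^{O(\log\log\log K)}$ falls short of this. A positive answer by PDAs would give Ruzsa--Szemer\'edi graphs with polynomially many induced matchings of linear size, whose existence is a well-known open problem \cite{FHS}. Linear coded placement may offer more freedom.
\item Can the exponent $2/3$ in Corollary~\ref{cor:linear} be replaced by $1/2$? A PDA with $F=K$, a constant cache fraction and $R=\exp(o(\sqrt{\log K}))$ would improve on the Behrend-type bound for the $(6,3)$ problem \cite{Beh,RS}.
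\item Are there explicit versions of these schemes that are useful for moderate $K$?
\end{itemize}

\appendices

\section{Proof of Lemma \ref{lem:geom}}\label{app:geom}

G1 is the usual bound on the measure of a spherical cap \cite[Lemma 2.2]{Ball}.

For G2, the variable $|\Theta u|^2$ has the Beta distribution with parameters $m/2$ and $(n-m)/2$. This is the distribution of the $(m/2)$th smallest of $n/2-1$ independent uniform variables on $[0,1]$. That order statistic is at least $\gamma$ only if some $(n-m)/2$ of the variables are at least $\gamma$. The union bound and $\binom{n/2-1}{m/2-1}\le\binom{n/2}{m/2}\le(en/m)^{m/2}$ give the claim.

For G3, take a maximal $\delta$-separated subset of the ball. Comparing volumes shows that it has at most $(1+2/\delta)^m$ points.

For G4 and G5, place a unit cube at each lattice point. The number of points of $\Z^m$ in a ball of radius $\rho$ then lies between the volumes of the balls of radii $\rho-\sqrt m/2$ and $\rho+\sqrt m/2$. In G4 we have $\sqrt m/2\le\delta\rho/4$, so the ratio of the two counts is at most
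\[
\left(\frac{1-3\delta/4}{1-\delta/4}\right)^m\le(1-\delta/2)^m\le e^{-\delta m/2}.
\]
In G5, the unit ball of $\mathbb R^n$ has volume at most $(2\pi e/n)^{n/2}$, so the count is at most $(3.5\sqrt{2\pi e}\,L)^n\le(15L)^n$.

\section{Proof of Lemma \ref{lem:adm}}\label{app:adm}

Write $z^{(i)}=z^{(i)}_{k,\lambda}$. This vector depends only on $\Theta_{k_1},\dots,\Theta_{k_i}$. By considering the first level at which a condition is violated, it suffices to prove two claims for each $i$.

\underline{\textit{Claim 1:}} Given $z^{(i-1)}$ with $|z^{(i-1)}|\le\kappa a_i/2$, condition A1 is violated at level $i$ with probability at most $\beta$.

We have $\Theta_{k_i}^T\lambda_i=|\lambda_i|\theta$, where $\theta$ is uniform on the sphere and independent of $z^{(i-1)}$. By G1, $\langle\theta,z^{(i-1)}\rangle\le\delta|z^{(i-1)}|$ except with probability at most $e^{-\delta^2n/2}\le e^{-\delta m/2}\le\beta$. When this inequality holds, the identity $\kappa^2/4+1=\kappa^2-3\delta$ and $\kappa<2$ give
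\[
|z^{(i-1)}+a_i\Theta_{k_i}^T\lambda_i|^2\le\left(\frac{\kappa^2}4+1+\delta\kappa\right)a_i^2\le\left(\kappa^2-\frac{\delta\kappa}2\right)a_i^2\le\left(\kappa-\frac\delta4\right)^2a_i^2 .
\]
By \eqref{eq:round}, rounding adds at most $\delta a_i/4$ to the norm, so A1 holds.

\underline{\textit{Claim 2:}} Given $z^{(i)}$ with $|z^{(i)}|\le\kappa a_i$, condition A2 is violated at level $i$ with probability at most $\beta$.

We may assume $z^{(i)}\ne0$. For a sibling $v\ne k_i$, the frame $\Theta_v$ is independent of $z^{(i)}$. A violation at $v$ implies
\[
\frac{|\Theta_vz^{(i)}|^2}{|z^{(i)}|^2}\ge\frac{(1-4\delta)^2}{\kappa^2}\ge\frac34(1-8\delta)(1-3\delta)\ge\frac34-9\delta .
\]
Since $\frac14+9\delta\le\frac14e^{36\delta}$, G2 bounds the probability of this event by $(4en/m)^{m/2}\,2^{-n}e^{18\delta n}$.

The function $y\ln(4e/y)$ is increasing on $(0,1)$, and \eqref{eq:n} gives $m/n\le\delta/\ln(1/\delta)$. Also $4e\ln(1/\delta)\le1/\delta$ for $\delta\le1/100$. Therefore
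\[
\frac mn\ln\frac{4en}m\le\frac{\delta}{\ln(1/\delta)}\ln\frac{4e\ln(1/\delta)}\delta\le2\delta,
\]
that is, $(4en/m)^{m/2}\le e^{\delta n}$. There are fewer than $Q\le2^ne^{-20\delta n}$ siblings. The union bound gives probability at most $e^{-\delta n}\le\beta$.

\section{Asymptotic Analysis of Scheme I}\label{app:asym}

Put $\ell=\log K$. In both cases below, $n$ is the least even integer with $n\ge\ell/((1-30\delta)r)$. Once \eqref{eq:n} is verified, Theorem~\ref{thm:I} provides at least $K$ users, of which we keep exactly $K$. We have
\begin{equation}\label{eq:rn}
\ell\le rn\le\frac{\ell}{1-30\delta}+2r .
\end{equation}

\underline{\textbf{Proof of Corollary \ref{cor:linear}:}} Put $\mu=K^{-\eta}$ and $\delta=c_0\,\eta^{1/3}\ln^{2/3}(1/\eta)$, where $c_0\ge2$ is a large absolute constant. If $\delta>1/100$, uncoded delivery with empty caches has $R=K\le K^{100\delta}$, which suffices. Assume that $\delta\le1/100$, and put
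\[
t=\ln(1/\delta),\qquad r=\lceil t/\delta\rceil .
\]
Since $\delta^3\ge\eta\ge1/\ell$, we have $t\le\ln(1/\eta)$ and $r\le2t/\delta\le2/\delta^2\le2\delta\ell$. As $\log\ell\le\eta\ell$, this gives $\ln(8r/\mu)=O(\eta\ell)$ and $m=O(\eta\ell/\delta)$, with constants independent of $c_0$. Thus $mt/\delta=O(\eta\ell t/\delta^2)$, whereas $n\ge\ell/r\ge\delta\ell/(2t)$. Because $\delta^3\ge c_0^3\eta t^2$, condition \eqref{eq:n} holds when $c_0$ is large enough.

Let $L=\lceil2^r/\delta\rceil$, so that $L<p$ and $L^n\ge2^{rn}\ge K$. Take for $X$ any $K$ points of $[L]^n$. Every point of $X+Z$ is the reduction of an integer vector of norm at most $3L\sqrt n$. By G5 and Theorem~\ref{thm:I},
\[
\log(RK)\le rm\log(3/\delta)+n\log(15L)\le rn+O(rmt+nt).
\]
Now $mt\le\delta n$ by \eqref{eq:n}, and $t\le\delta r$. By \eqref{eq:rn} and $r\le2\delta\ell$, we also have $rn=\ell+O(\delta\ell)$. Hence $\log R=O(\delta\ell)$, as required. The final assertion of the corollary is the case $\eta=(\log\ell)/\ell$.

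\underline{\textbf{Proof of Corollary \ref{cor:poly}:}} Put $\delta=\epsilon/100$ and $X=\F_p^n$. Since $r\le\sqrt\ell$, we have $n\ge\sqrt\ell$ and $m=O_{\epsilon,\mu}(\log\ell)$, so \eqref{eq:n} holds for large $K$. For large $K$, \eqref{eq:rn} gives $rn\le(1+\epsilon/2)\ell$ and $n\le2\ell/r$, and moreover
\[
\log p\le r+2+\tfrac32\log n+2\log(1/\delta)\le r+2\log\ell .
\]
It follows that
\[
\log F=n\log p\le(1+\epsilon/2)\ell+\frac{4\ell\log\ell}r .
\]
Finally, $X+Z=X$ and $m=O(\epsilon^{-1}\log(r/\mu))$. Therefore
\[
\log R\le rm\log(3/\delta)=O\big(r\epsilon^{-1}\log(2/\epsilon)\log(r/\mu)\big).
\]

\end{document}
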